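\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}

\title{Exact Lifshitz tails for the Anderson model\\ on a regular tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Anderson model with i.i.d.\ site and bond disorder on the regular tree of degree $d+1$. Its integrated density of states $N$ vanishes doubly exponentially at the bottom $E_0$ of the spectrum. The sharpest result so far, for site percolation, identifies the leading order of $\log|\log N|$. We identify the leading order of $\log N$ itself, for all $d\geq2$ and a large class of disorder laws:
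\[
\log N(E_0+\epsilon)\sim-\Phi(R)\,d^{R},\qquad R=\pi d^{1/4}\epsilon^{-1/2},\qquad\epsilon\downarrow0.
\]
Here $\Phi$ is a positive continuous \emph{periodic} function, given by a variational formula and in general not constant. As a consequence we prove the conjectures of Bapst and Semerjian on the moments of the density of states, together with two further terms, and we obtain the same precision for lamplighter walks. The proof slices the tree along a backbone to infinity and then computes the cost of driving the Green function recursion on one slice through a bottleneck.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

We describe the problem in Section~\ref{s:back} and set up the model in Section~\ref{s:model}. The theorems are stated in Section~\ref{s:main} and compared with earlier work in Section~\ref{s:disc}.

\subsection{Background and motivation}\label{s:back}

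A random Schr\"odinger operator has spectrum near its lowest energy $E_0$ only because of rare large regions that are almost free of disorder. The integrated density of states $N(E_0+\epsilon)$ is therefore extremely small, which is known as a \emph{Lifshitz tail}. On Euclidean lattices the asymptotics of $\log N$, including the constant, go back to Donsker and Varadhan \cite{DV} (see also \cite{BK}).

On the regular tree of degree $d+1$, or Bethe lattice, the relevant regions have radius close to $R=\pi d^{1/4}\epsilon^{-1/2}$ and volume of order $d^R$, so a doubly exponential tail is expected \cite{BST}. The Euclidean methods fail, because the boundary of such a region is as large as the region. The following is known.
\begin{itemize}
\item[(I)] \emph{The exponent.} The relation $\log\log|\log N|\sim\frac12\log(1/\epsilon)$ holds for subcritical bond percolation (see \cite{MS,BS}), and was proved for site disorder by Hoecker-Escuti and Schumacher \cite{HS}.
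\item[(II)] \emph{The constant in the inner exponent.} Bapst and Semerjian \cite{BS} conjectured asymptotics for the moments of $N$, for site disorder and for bond disorder, that correspond to $\log|\log N|\sim R\log d$. They proved the lower bounds. An and Pan \cite{AP} recently proved the matching upper bound for site percolation with parameter $\frac12$, in the course of finding the return probability of the lamplighter walk.
\end{itemize}
Sznitman \cite{Sz} studied the analogous problem for Poisson obstacles in hyperbolic space.

Even where (II) is available, it determines $\log N$ only up to a factor $\ee^{o(R)}$. In this paper we determine $\log N$ up to a factor $1+o(1)$, which is the precision of the Donsker--Varadhan theorem. Our starting point is a device introduced by den Hollander and Wang \cite{dHW} for the annealed parabolic Anderson model with double-exponential potential. They view the tree from a backbone to infinity, cut it into finite rooted trees, and place the cuts, by the pigeonhole principle, where they do little harm.

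\subsection{The Anderson model on a regular tree}\label{s:model}

\subsubsection{Notations and definitions}

Let $\cT$ be the regular tree of degree $d+1$, $d\geq2$, with a designated vertex $\cO$. Attach i.i.d.\ variables $V(x)\in[0,\infty]$ to the vertices and, independently, i.i.d.\ variables $b(e)\in[0,1]$ to the edges. Define
\[
(Hf)(x)=[d+1+V(x)]f(x)-\sum_{y\sim x}b(\{x,y\})f(y)
\]
on $\ell^2(\{V<\infty\})$. Functions of $H$ are extended by zero to $\ell^2(\cT)$. For $b\equiv1$ this is $H=-\Delta+V$. Since the adjacency operator of $\cT$ has norm $2\sqrt d$, we have $H\geq E_0=(\sqrt d-1)^2$. The integrated density of states is
\[
N(E)=\EE\,\langle\delta_\cO,1_{(-\infty,E]}(H)\delta_\cO\rangle .
\]
For a finite set $A$, let $\lambda(A)$ be the lowest eigenvalue of the restriction of $H$ to $A$, with $\lambda(A)=\infty$ if $V\equiv\infty$ on $A$.

Fix a \emph{backbone}, i.e., a ray from $\cO$ to infinity. The neighbour of $x$ in the direction of its end is the parent of $x$. The other $d$ neighbours form the set $\ch(x)$ of children. Every vertex counts as a descendant of itself. Let $\cT^*$ be the tree of descendants of $\cO$, and let $\cT^*_n$ consist of its generations $0,\dots,n-1$.

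A \emph{skeleton} is a finite connected set $S\subset\cT^*$ containing $\cO$. Its boundary $\partial S$ is the set of children of vertices of $S$ that are not in $S$. We have $|\partial S|=(d-1)|S|+1$, and there are at most $\binom{dk}{k}\leq(\ee d)^k$ skeletons of size $k$.

\subsubsection{Assumption on the disorder}

\begin{assumption}\label{ass}{\bf [Disorder]}
{\rm $\PP(V=0,\,b=1)<1$, and there is an $a\in(0,\frac13)$ such that
\[
\PP(V\leq\kappa,\ b\geq1-\kappa)\geq\exp[-\exp(\kappa^{-a})]\qquad\text{for all small }\kappa>0.
\]}
\end{assumption}

This is assumed throughout. It covers uniform and Bernoulli disorder of any strength, site and bond percolation with any parameter in $(0,1)$, and all the laws considered in \cite{BS} (on a tree, signs of bond weights can be gauged away).

Put $v_x=V(x)/\sqrt d$ and let $b_y$ be the weight of the edge from $y$ to its parent. Define the \emph{defects}
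\[
\zeta_x=v_x+\max_{y\in\ch(x)}(1-b_y^2),
\]
which are i.i.d., and write $F(\kappa)=\PP(\zeta_\cO\leq\kappa)$. Fix $\beta\in(3,1/a)$ and put $\kappa_j=j^{-\beta}$. Since $F(3\kappa)\geq\PP(V\leq\kappa,\,b\geq1-\kappa)^d$, we have $F>0$ on $(0,\infty)$ and $|\log F(\kappa_j)|\leq\ee^{o(j)}$. Hence
\begin{equation}\label{delta}
\delta(z)=\sum_{j\in\N,\ j>z}\big[4j^2\kappa_j+d^{-j}|\log F(\kappa_j)|\big]\longrightarrow0,\qquad z\to\infty.
\end{equation}

\subsubsection{Reformulation}

For $R\in[4,\infty]$ put
\[
\theta=\pi/R,\qquad e_R=2-2\cos\theta,\qquad E(R)=E_0+\sqrt d\,e_R .
\]
Given $n$, set $u_x=0$ on generation $n$ of $\cT^*$, and define
\begin{equation}\label{rec}
u_x=\Big[2\cos\theta+v_x-\frac1d\sum_{y\in\ch(x)}b_y^2u_y\Big]^{-1},\qquad x\in\cT^*_n.
\end{equation}
If some child has $u_y=\infty$, or if the bracket is $\leq0$, then we set $u_x=\infty$ and say that $x$ \emph{explodes}. This is the Green function recursion of \cite{AAT}. The value $u_x$ is non-decreasing in $n$, in $\theta$, in the $b_y$ and in the $u_y$, and is non-increasing in $v_x$. Let $q_n(R)$ be the probability that $\cO$ explodes.

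\begin{lemma}\label{l:key}{\bf [Eigenvalues and explosion]}
$q_n(R)=\PP(\lambda(\cT_n^*)\leq E(R))$.
\end{lemma}

\begin{proof}
Apply Gaussian elimination to the restriction of $d^{-1/2}(H-E(R))$ to $\cT^*_n$, starting from the leaves. The pivots are the brackets in \eqref{rec}. The matrix is positive definite if and only if they are all positive.
\end{proof}

We use a coordinate in which the recursion without disorder is a unit shift. Let
\[
U_R(z)=\cos\theta-\sin\theta\cot(z\theta),\quad 0<z<R,\qquad U_R(R)=\infty,\qquad U_\infty(z)=1-1/z .
\]
These functions are increasing and vanish at $z=1$. Moreover, $U_R(R-1)=2\cos\theta$ for $R<\infty$, and $U_R(z+1)=1/(2\cos\theta-U_R(z))$ for $z<R-1$. Call $z_x=z_x^{R,n}=U_R^{-1}(u_x)\in[1,R]$ the \emph{phase} of $x$. Explosion means phase $R$. If no child of $x$ explodes, then, with $U_R^{-1}(-\infty)=0$,
\begin{equation}\label{phase}
z_x=\min\Big\{R,\ 1+U_R^{-1}\Big(\frac1d\sum_{y\in\ch(x)}b_y^2u_y-v_x\Big)\Big\}\leq1+\max_{y\in\ch(x)}z_y .
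\end{equation}

For $R=\infty$ we have $u_x<1$, and \eqref{rec} gives
\begin{equation}\label{edge}
\frac1d\sum_{y\in\ch(x)}\frac1{z_y}\ \leq\ \frac1{z_x-1}\ \leq\ \zeta_x+\frac1d\sum_{y\in\ch(x)}\frac1{z_y}.
\end{equation}
Let $Z_x$ be the increasing limit of $z_x^{\infty,n}$ as $n\to\infty$, and put $Z=Z_\cO$. By \eqref{rec}, $Z_x=\infty$ forces $\zeta_x=0$ and $Z_y=\infty$ for all children, and hence forces zero defect at all descendants of $x$. So $Z_x<\infty$ a.s., and the $Z_x$ satisfy \eqref{phase}--\eqref{edge} with $R=\infty$. For each skeleton $S$, the variables $(Z_y)_{y\in\partial S}$ are independent copies of $Z$.

\subsubsection{Variational formula}

The disorder enters the answer only through the tail of $Z$.

\begin{proposition}\label{p:J}{\bf [Tail of the phase at the spectral edge]}
There is a convex and strictly increasing function $J\colon\R\to(0,\infty)$ with $J(z+1)=dJ(z)$ such that
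\[
\log\PP(Z\geq z)=-[1+o(1)]\,J(z),\qquad z\to\infty.
\]
\end{proposition}

This is proved in Appendix~\ref{a:J}. By convexity, the right derivative of $J$ at $z$ is at most $J(z+1)-J(z)=(d-1)J(z)$. Hence, for some $c_1,c_2\in(0,\infty)$,
\begin{equation}\label{Jreg}
c_1d^z\leq J(z)\leq c_2d^z,\qquad J(z+\eta)\leq\ee^{(d-1)\eta}J(z),\qquad z\in\R,\ \eta\geq0 .
\end{equation}

Let $S$ be a skeleton and let $m\in(0,\infty)^{\partial S}$. Call $(S,m)$ \emph{admissible} if the recursion
\begin{equation}\label{mrec}
\frac1{m_x+1}=\frac1d\sum_{y\in\ch(x)}\frac1{m_y},\qquad x\in S,
\end{equation}
yields $m_x>0$ on $S\setminus\{\cO\}$ and $m_\cO\leq0$. In the variables $u=1+1/m$, this is \eqref{rec} with $\theta=0$, $v\equiv0$, $b\equiv1$, and admissibility says that $\cO$ explodes and no other vertex does. Define
\begin{equation}\label{chi}
\chi(s)=\inf_{(S,m)\text{ admissible}}\ \sum_{y\in\partial S}J(s-m_y),\qquad\Phi(s)=d^{-s}\chi(s),\qquad s\in\R .
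\end{equation}

\subsection{The Lifshitz tail and its consequences}\label{s:main}

\begin{theorem}\label{t:main}{\bf [Exact Lifshitz tail]}
For every $d\geq2$, under Assumption~\ref{ass},
\[
\log N(E_0+\epsilon)=-[1+o(1)]\ \Phi\Big(\frac{\pi d^{1/4}}{\sqrt\epsilon}\Big)\ d^{\,\pi d^{1/4}/\sqrt\epsilon},\qquad\epsilon\downarrow0 .
\]
\end{theorem}

\begin{theorem}\label{t:chi}{\bf [The prefactor]}
(a) $\Phi$ is $1$-periodic and Lipschitz continuous, and $\ee^{-2}c_1d^s\leq\chi(s)\leq J(s)$.\\
(b) Let $d\geq25$, $b\equiv1$ and $\PP(V=0)=1-\PP(V=\infty)=p\in(0,(\ee d)^{-2}]$. Then $\Phi(\frac12)\geq\frac{\sqrt d}{20}\Phi(0)$. In particular, $\Phi$ is not constant when $d>400$.
\end{theorem}

For $\tau>0$, let $r=r(\tau)$ solve $r^3d^r=\tau$, and put
\[
\Theta(\tau)=\pi^2\frac{\tau}{r^2}+\Xi(r)\frac{\tau}{r^3},\qquad\Xi(r)=\min_{s\in\R}\big[d^s\Phi(r+s)-2\pi^2s\big].
\]
The function $\Xi$ is continuous and $1$-periodic, so that
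\begin{equation}\label{Thexp}
\Theta(\tau)=(\pi\log d)^2\frac{\tau}{\log^2\tau}\Big[1+\frac{6\log\log\tau+O(1)}{\log\tau}\Big].
\end{equation}

\begin{theorem}\label{t:lap}{\bf [Heat kernel, moments and lamplighters]}
(a) As $t\to\infty$,
\[
\log\EE\langle\delta_\cO,\ee^{-tH}\delta_\cO\rangle=-E_0t-\Theta(\sqrt d\,t)+o(t/\log^3t).
\]
(b) Suppose that $V\in[0,w]\cup\{\infty\}$ a.s.\ for some $w\in[0,\infty)$, and put $\Lambda=2\sqrt d+w$. As $n\to\infty$, along even $n$ if $w=0$,
\[
\log\int(d+1+w-E)^n\,N(\dd E)=n\log\Lambda-\Theta(n\sqrt d/\Lambda)+o(n/\log^3n).
\]
(c) Let $p_{2n}$ be the return probability of the switch--walk--switch lamplighter walk over $\cT$, with lamps resampled uniformly from $\ell\geq2$ states. With $\Theta$ computed for site percolation with parameter $1/\ell$,
\[
\log p_{2n}=2n\log\frac{2\sqrt d}{d+1}-\Theta(n)+o(n/\log^3n).
\]
\end{theorem}

Sections~\ref{s:lb} and \ref{s:ub} contain the proof of Theorem~\ref{t:main}. Theorems~\ref{t:chi} and \ref{t:lap} are proved in Appendices~\ref{a:chi} and \ref{a:lap}.

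\subsection{Discussion}\label{s:disc}

{\bf 1.} Keeping only the leading term of \eqref{Thexp} in Theorem~\ref{t:lap}(b) gives the two conjectures of \cite{BS}, for site disorder ($w>0$, $b\equiv1$) and for bond disorder ($V\equiv0$). Doing the same in (c) with $\ell=2$ gives the theorem of \cite{AP}. The terms of order $n\log\log n/\log^3n$ and $n/\log^3n$ appear to be new in all these cases.

\medskip\noindent
{\bf 2.} On Euclidean lattices, a uniformly distributed potential produces an extra factor $\log(1/\epsilon)$ in $\log N$. The heuristic formula for the tree (see \cite{BST,BS}) has the same factor. Theorem~\ref{t:main} shows that this factor is absent. The reason is that a vertex at distance $j$ from the boundary of the clearing only needs a defect of size $\kappa_j$, and such vertices make up a fraction of order $d^{-j}$ of the clearing. Theorem~\ref{t:chi}(b) shows that $d^{-R}\log N$ need not converge, so the periodic prefactor cannot be dispensed with.

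\medskip\noindent
{\bf 3.} To explode, the phase must climb from $1$ to $R$. The first steps take place near the boundary of the clearing, where probability and entropy compete. They produce $J$. In the long middle stretch, where $u_x$ is close to the parabolic fixed point $1$, a convexity argument shows that equal phases among siblings are essentially optimal. The last steps involve too few vertices to cost anything, but unequal phases can help there. They produce the infimum in \eqref{chi}.

\medskip\noindent
{\bf 4.} The slicing in Section~\ref{s:slice} is that of \cite{dHW}, applied to a quadratic form instead of to local times. Our boundary values $u_y$ play the role of the ``tadpoles'' that replace the removed subtrees in that paper. Finite rooted trees also appear in \cite{HS}. The comparison of traces in Lemma~\ref{l:dim} is a standard von Neumann dimension argument, used for this purpose in \cite{AP}. For one-dimensional Lifshitz tails as passage through a bottleneck see \cite{EM}, and for periodic prefactors in branching processes see \cite{BB}.

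\medskip\noindent
{\bf 5.} We do not have a closed formula for $\Phi$, and we leave two questions open.
\begin{itemize}
\item[(1)] Is $\Phi$ non-constant for every $d$ and every disorder law?
\item[(2)] Is the bound $a<\frac13$, which makes $\sum_jj^2\kappa_j$ finite, optimal?
\end{itemize}

\section{Proof of the main theorem: lower bound}\label{s:lb}

Section~\ref{s:test} bounds $N$ from below by an explosion probability. Section~\ref{s:grow} estimates the cost of a high phase, and Section~\ref{s:expl} assembles high phases into an explosion.

\subsection{Restriction to a finite tree}\label{s:test}

\begin{lemma}\label{l:test}{\bf [Test functions]}
For $4\leq R<R'<\infty$ and $n\in\N$,
\[
N(E(R))\geq\frac{E(R)-E(R')}{E(R)\,|\cT^*_n|}\,q_n(R').
\]
\end{lemma}

\begin{proof}
Let $\Pi=1_{(-\infty,E(R)]}(H)$. Suppose that $\lambda(\cT_n^*)\leq E(R')$, and let $f$ be a corresponding unit eigenvector, extended by zero. Since $H\geq0$,
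\[
E(R')\geq\langle f,Hf\rangle\geq E(R)(1-\|\Pi f\|^2).
\]
Also $\|\Pi f\|^2\leq\sum_{x\in\cT_n^*}\langle\delta_x,\Pi\delta_x\rangle$. Take expectations and use Lemma~\ref{l:key}.
\end{proof}

\subsection{The cost of a high phase}\label{s:grow}

The next lemma does not rely on Proposition~\ref{p:J}, and is used in its proof.

\begin{lemma}\label{l:grow}{\bf [Adding generations]}
Let $R\in[4,\infty]$ and $n,k\in\N$. Suppose that $z-\delta(z)\geq1$ and $z+k\leq R$. Then
\[
\PP\big(z_\cO^{R,n+k}\geq z+k-\delta(z)\big)\geq\ee^{-\delta(z)d^{z+k}}\,\PP\big(z_\cO^{R,n}\geq z\big)^{d^k}.
\]
The same holds with both phases replaced by $Z$.
\end{lemma}

\begin{proof}
We have $1/U_R'(s)=\sin^2(s\theta)/(\theta\sin\theta)\leq2s^2$ for finite $R$, and $1/U_\infty'(s)=s^2$. Suppose that all children of $x$ have phase at least $s\in[1,R-1]$. Since $0\leq U_R(s)\leq2$, the argument of $U_R^{-1}$ in \eqref{phase} is at least $U_R(s)-2\zeta_x$. Hence
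\[
z_x\geq s+1-4s^2\zeta_x .
\]
This is also true if a child explodes.

Let $i=\lfloor z\rfloor$. Require that all $d^k$ vertices of generation $k$ have phase at least $z$. Require also, for $l=1,\dots,k$, that all vertices of generation $k-l$ have defect at most $\kappa_{i+l}$. By induction on $l$, generation $k-l$ then has phases at least $z+l-\sum_{j=i+1}^{i+l}4j^2\kappa_j$. The requirements are independent. Those on the defects have probability
\[
\exp\Big[-\sum_{l=1}^kd^{k-l}|\log F(\kappa_{i+l})|\Big]\geq\exp[-\delta(z)d^{z+k}].\qedhere
\]
\end{proof}

\begin{lemma}\label{l:high}{\bf [Crossing the bottleneck]}
For fixed $m>0$, as $R\to\infty$ and uniformly in $n\geq\frac32R$,
\[
-\log\PP(z_\cO^{R,n}\geq R-m)\leq[1+o(1)]\,J(R-m).
\]
\end{lemma}

\begin{proof}
Fix $0<\eta<\min\{m,\frac12\}$. By \eqref{delta} and Proposition~\ref{p:J}, there is an integer $i\geq2$ such that $\delta(z)\leq\eta$ and $\frac12\PP(Z\geq z)\geq\ee^{-(1+\eta)J(z)}$ for all $z\geq i$. Choose $n_1$ such that
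\[
\PP(Z-z_\cO^{\infty,n_1}>\eta)\leq\tfrac12\PP(Z\geq i+2).
\]
For large $R$ we have $U_R(z)\leq U_\infty(z+\eta)$ on $[i,i+1]$. Since $u_\cO$ is monotone in $\theta$, we get for $z\in[i,i+1]$ that
\[
\PP(z_\cO^{R,n_1}\geq z)\geq\PP(z_\cO^{\infty,n_1}\geq z+\eta)\geq\tfrac12\PP(Z\geq z+2\eta)\geq\ee^{-(1+\eta)J(z+2\eta)}.
\]
Write $R-m+\eta=z+k$ with $z\in[i,i+1)$ and $k\in\N$. For large $R$ we have $n\geq n_1+k$, so Lemma~\ref{l:grow} gives
\[
-\log\PP(z_\cO^{R,n}\geq R-m)\leq\eta\,d^{R-m+\eta}+(1+\eta)J(R-m+3\eta).
\]
Use \eqref{Jreg} and let $\eta\downarrow0$.
\end{proof}

\subsection{Explosion and conclusion}\label{s:expl}

\begin{proposition}\label{p:lb}{\bf [Lower bound on the explosion probability]}
As $R\to\infty$, uniformly in $n\geq2R$, $-\log q_n(R)\leq[1+o(1)]\chi(R)$.
\end{proposition}

\begin{proof}
Fix an admissible pair $(S,m)$ and $0<\eta<\min_ym_y$. Given finite values $u_y$ on $\partial S$, consider the symmetric matrix on $S$ with diagonal entries
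\[
2\cos\theta+v_x-\frac1d\sum_{y\in\ch(x)\cap\partial S}b_y^2u_y
\]
and with entries $-b(e)/\sqrt d$ on the edges. As in Lemma~\ref{l:key}, $\cO$ explodes if and only if this matrix is not positive definite.

Take $\theta=0$, $v\equiv0$, $b\equiv1$ and $u_y=1+1/m_y$. By admissibility the lowest eigenvalue is $\leq0$. By the Perron--Frobenius theorem its eigenvector is strictly positive. So this eigenvalue becomes strictly negative when $m_y$ is replaced by $m_y-\eta$. Note that $U_R(R-m_y+\eta)\to1+1/(m_y-\eta)$ as $R\to\infty$. By continuity and monotonicity, there is a $\kappa>0$ such that, for large $R$, the root explodes on the event
\[
\{\zeta_x\leq\kappa\text{ for all }x\in S\}\cap\{z_y\geq R-m_y+\eta\text{ for all }y\in\partial S\}.
\]
These conditions are independent. By Lemma~\ref{l:high} and \eqref{Jreg}, and since $\eta$ is arbitrary,
\begin{equation}\label{onepair}
-\log q_n(R)\leq[1+o(1)]\sum_{y\in\partial S}J(R-m_y).
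\end{equation}

Finally, fix $\eta'>0$ and choose a near-minimiser in \eqref{chi} at each point of a fine finite grid in $[0,1]$. By \eqref{Jreg} and $J(z+1)=dJ(z)$, for every $R$ one of these finitely many pairs has $\sum_yJ(R-m_y)\leq(1+\eta')\chi(R)$. Apply \eqref{onepair} to each of them.
\end{proof}

Apply Lemma~\ref{l:test} with $R'=R+1/R$ and $n=\lceil2R'\rceil$. The prefactor is $\ee^{-O(R)}$. By Proposition~\ref{p:lb} and Theorem~\ref{t:chi}(a),
\begin{equation}\label{LB}
\log N(E(R))\geq-[1+o(1)]\chi(R).
\end{equation}

\section{Proof of the main theorem: upper bound}\label{s:ub}

The upper bound takes four steps.
\begin{itemize}
\item[(I)] \emph{Slice} the tree along the backbone, to bound $N$ by $q_n$ with $n$ polynomial in $R$ (Section~\ref{s:slice}).
\item[(II)] \emph{Extract a skeleton} from an explosion, and compare the phases on its boundary with independent copies of $Z$ (Section~\ref{s:bottom}).
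\item[(III)] Show deterministically that these phases \emph{cost at least} $[1-o(1)]\chi(R)$ (Sections~\ref{s:middle}--\ref{s:top}).
\item[(IV)] \emph{Sum over skeletons} (Section~\ref{s:sum}).
\end{itemize}

\subsection{Backbone and slicing}\label{s:slice}

Fix $E>E_0$ and $L\in\N$. Let $B_{2L}(x)$ be the ball of radius $2L$ around $x$, and put
\[
\mathcal B=\big\{x\in\cT\colon\lambda(B_{2L}(x))\leq E+2\sqrt d/L\big\}.
\]

\begin{lemma}\label{l:slice}{\bf [Choice of the cuts]}
If $f\neq0$ lies in the domain of $H$ and vanishes on $\mathcal B$, then $\langle f,Hf\rangle>E\|f\|^2$.
\end{lemma}

\begin{proof}
Let $h\colon\cT\to\Z$ be the height function that vanishes at $\cO$ and increases by $1$ from parent to child. Divide the edges into $L$ classes according to the height of the child modulo $L$. Since $2\sum_{\{x,y\}}|f(x)f(y)|\leq2\sqrt d\,\|f\|^2$, some class contributes at most $2\sqrt d\,\|f\|^2/L$ to this sum. Removing that class cuts $\cT$ into copies $C$ of $\cT_L^*$, and
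\[
\langle f,Hf\rangle\geq\sum_C\langle f1_C,Hf1_C\rangle-\frac{2\sqrt d}L\|f\|^2 .
\]
If $f1_C\neq0$, then $C\subset B_{2L}(x)$ for some $x\notin\mathcal B$, and so $\lambda(C)>E+2\sqrt d/L$. The claim follows.
\end{proof}

\begin{lemma}\label{l:dim}{\bf [Reduction to one finite tree]}
$N(E)\leq\PP\big(\lambda(\cT^*_{4L+1})\leq E+2\sqrt d/L\big)$.
\end{lemma}

\begin{proof}
Let $\Pi=1_{(-\infty,E]}(H)$ and let $Q$ be multiplication by $1_{\mathcal B}$. By Lemma~\ref{l:slice}, $Q$ is injective on the range of $\Pi$. So the partial isometry $Y$ in the polar decomposition of $Q\Pi$ satisfies $Y^*Y=\Pi$ and $YY^*\leq Q$.

The operator $Y$ is the strong limit of $Q\Pi(\Pi Q\Pi+\eta)^{-1/2}$ as $\eta\downarrow0$. It is therefore a measurable function of the disorder. It is also equivariant under all automorphisms of $\cT$, because $\mathcal B$ does not depend on the backbone. For each $x$, some automorphism exchanges $x$ and $\cO$. Hence
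\[
N(E)=\sum_x\EE|Y(x,\cO)|^2=\sum_x\EE|Y(\cO,x)|^2\leq\PP(\cO\in\mathcal B).
\]
Finally, $B_{2L}(\cO)$ lies in the copy of $\cT^*_{4L+1}$ rooted at the $2L$-th ancestor of $\cO$.
\end{proof}

\subsection{The cost of an explosion}

Throughout this subsection, $R$ is large, $n\leq R^5$, and $\cO$ explodes. All error terms are deterministic and uniform in $n$. For a constant $M\in\N$, to be chosen in Lemma~\ref{l:middle}, define the skeletons $S^+\subset S\subset\cT_n^*$ by
\[
\begin{aligned}
S&=\{x\colon x\text{ has a descendant with phase}>\sqrt R\},\\
S^+&=\{x\colon x\text{ has a descendant with phase}>R-M\},
\end{aligned}
\]
and put
\[
\Sigma=\sum_{y\in\partial S}J(z_y),\qquad\Sigma^+=\sum_{y\in\partial S^+}J(z_y).
\]

Call a vertex of a skeleton terminal if none of its children is in the skeleton. By \eqref{phase}, each terminal vertex of $S$ has a child in $\partial S$ with phase $>\sqrt R-1$. Each vertex of $S$ has a terminal descendant, and each terminal vertex is a descendant of at most $n$ vertices of $S$. The same reasoning applies to $S^+$. Hence
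\begin{equation}\label{size}
|S|\leq\frac{n\,\Sigma}{J(\sqrt R-1)},\qquad|S^+|\leq\frac{n\,\Sigma^+}{J(R-M-1)}.
\end{equation}

\subsubsection{Low phases}\label{s:bottom}

\begin{lemma}\label{l:bottom}{\bf [Comparison with the spectral edge]}
$Z_y\geq z_y-O(R^{-1/2})$ for all $y\in\partial S$.
\end{lemma}

\begin{proof}
Taylor expansion gives $U_R(z)=1-1/z+O(R^{-3/2})$ uniformly in $1\leq z\leq\sqrt R$. All descendants $x$ of $y$ up to generation $n$ have phase in this range, and so $u_x\leq1-1/(2\sqrt R)$.

Let $u^0\leq u$ solve \eqref{rec} with $\theta=0$ and the same $n$. For $x\in\cT^*_n$ below $y$,
\[
u_x-u^0_x=u_xu^0_x\Big[e_R+\frac1d\sum_{x'\in\ch(x)}b_{x'}^2(u_{x'}-u^0_{x'})\Big].
\]
The maximum $D$ of $u_x-u_x^0$ over the descendants of $y$ therefore satisfies $D\leq(1-1/(2\sqrt R))(e_R+D)$. Hence $D\leq2\sqrt R\,e_R=O(R^{-3/2})$, and
\[
1/Z_y\leq1-u_y^0\leq1/z_y+O(R^{-3/2}).
\]
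The claim follows because $z_y^2\leq R$.
\end{proof}

\subsubsection{Intermediate phases}\label{s:middle}

\begin{lemma}\label{l:middle}{\bf [Convexity in the bottleneck]}
For every $\eta>0$ there is an $M\in\N$ such that $\Sigma^+\leq(1+\eta)\Sigma$ for all large $R$.
\end{lemma}

\begin{proof}
Let $\varrho$ be a smooth probability density supported in $[0,1]$, and put
\[
K(z)=\int_0^1J(z+\alpha t)\varrho(t)\,\dd t+\alpha d^z .
\]
By \eqref{Jreg} we can fix $\alpha>0$ such that $J\leq K\leq(1+\eta)J$. The function $K$ is smooth, with $K'>0$, $K''>0$ and $K(z+1)=dK(z)$. So $K''/K'$ is positive, continuous and periodic. Choose $M$ such that $K''\geq2K'/M$.

Since $U_R''/U_R'=-2\theta\cot(z\theta)$, we have
\[
(K\circ U_R^{-1})''(U_R(z))=\frac{K''(z)+2\theta\cot(z\theta)K'(z)}{U_R'(z)^2}.
\]
For $0<z\leq R-M$ we have $\theta\cot(z\theta)\geq-\theta\cot(M\theta)\geq-1/M$. Hence $K\circ U_R^{-1}$ is convex on $(-\infty,U_R(R-M)]$.

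If $x\in S\setminus S^+$, then all its children have phase at most $R-M$. By \eqref{phase} and Jensen's inequality,
\[
K(z_x)\leq d\,(K\circ U_R^{-1})\Big(\frac1d\sum_{y\in\ch(x)}u_y\Big)\leq\sum_{y\in\ch(x)}K(z_y).
\]
Iterating this from $\partial S^+$ down to $\partial S$ gives $\sum_{y\in\partial S^+}K(z_y)\leq\sum_{y\in\partial S}K(z_y)$.
\end{proof}

\subsubsection{High phases}\label{s:top}

\begin{lemma}\label{l:top}{\bf [Emergence of the variational formula]}
For fixed $M$, $\Sigma^+\geq[1-o(1)]\chi(R)$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma^+\leq\chi(R)$. Since $\chi\leq J$, \eqref{size} gives $|\partial S^+|\leq d^{M+2}R^5$, and so
\[
\gamma:=e_R\log_d|\partial S^+|=O(R^{-2}\log R).
\]
For $y\in\partial S^+$ put $\mu_y=R-z_y\geq M$. Then $u_y=\cos\theta+\sin\theta\cot(\mu_y\theta)\leq1+1/\mu_y$.

\medskip\noindent
{\bf 1.} Consider two recursions without disorder, with the same convention for explosion as in \eqref{rec}:
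\[
\begin{aligned}
\hat u_x&=\Big[2-e_R-\frac1d\sum_{y\in\ch(x)}\hat u_y\Big]^{-1}\ \text{ on }S^+,&\qquad\hat u_y&=1+\frac1{\mu_y}\ \text{ on }\partial S^+,\\
\tilde u_x&=\Big[2-\frac1d\sum_{y\in\ch(x)}\tilde u_y\Big]^{-1}\ \text{ on }S^+,&\qquad\tilde u_y&=1+\frac1{\mu_y}+\gamma\ \text{ on }\partial S^+.
\end{aligned}
\]
Both solutions exceed $1$ everywhere. By monotonicity $\hat u\geq u$, so $\hat u_\cO=\infty$. We claim that also $\tilde u_\cO=\infty$.

Suppose not, so that $\tilde u$ is finite everywhere. Let $n_x$ be the number of descendants of $x$ in $\partial S^+$, and put $\gamma_x=\gamma-e_R\log_dn_x\geq0$. We show by induction that $\hat u_x+\gamma_x\leq\tilde u_x$, which contradicts $\hat u_\cO=\infty$. The inequality holds on $\partial S^+$. Assume that it holds at the children of $x$. By concavity of the logarithm, $\frac1d\sum_{y\in\ch(x)}\gamma_y\geq\gamma_x+e_R$. Hence
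\[
0<\frac1{\tilde u_x}\leq2-e_R-\frac1d\sum_{y\in\ch(x)}\hat u_y-\gamma_x .
\]
So $\hat u_x$ is finite and $\tilde u_x-\hat u_x\geq\tilde u_x\hat u_x\gamma_x\geq\gamma_x$, as required.

\medskip\noindent
{\bf 2.} Pick a vertex at which $\tilde u$ explodes while it is finite at all other descendants. The part of $S^+$ below this vertex, with boundary values $m_y=\mu_y/(1+\gamma\mu_y)$, is a copy of an admissible pair. Therefore
\[
\chi(R)\leq\sum_{y\in\partial S^+}J(R-m_y).
\]
If $\mu_y\leq\sqrt R$, then $m_y\geq\mu_y-\gamma R=\mu_y-o(1)$, and so $J(R-m_y)\leq[1+o(1)]J(z_y)$ by \eqref{Jreg}. If $\mu_y>\sqrt R$, then $m_y\geq\sqrt R-o(1)$, and all such $y$ together contribute $O(R^5d^{R-\sqrt R})=o(\chi(R))$. Thus $\chi(R)\leq[1+o(1)]\Sigma^++o(\chi(R))$.
\end{proof}

\subsection{Summation over skeletons and conclusion}\label{s:sum}

\begin{proposition}\label{p:ub}{\bf [Upper bound on the explosion probability]}
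As $R\to\infty$, uniformly in $n\leq R^5$, $-\log q_n(R)\geq[1-o(1)]\chi(R)$.
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1)$ and put $A_R=J(\sqrt R-1)/R^5$, which tends to infinity. Let $R$ be large and suppose that $\cO$ explodes. Lemmas~\ref{l:middle}--\ref{l:top} give $\Sigma\geq(1-\eta)\chi(R)$, and \eqref{size} gives $\Sigma\geq A_R|S|$. Lemma~\ref{l:bottom} and \eqref{Jreg} give $\sum_{y\in\partial S}J(Z_y)\geq(1-\eta)\Sigma$. Hence there is a skeleton $S$ with
\begin{equation}\label{witness}
\sum_{y\in\partial S}J(Z_y)\geq(1-\eta)^3\chi(R)+\eta(1-\eta)A_R|S| .
\end{equation}

By Proposition~\ref{p:J}, $C_\eta=\EE\,\ee^{(1-\eta)J(Z)}$ is finite. For a fixed skeleton of size $k$, the left-hand side of \eqref{witness} is a sum of at most $dk$ independent copies of $J(Z)$. The exponential Chebyshev inequality and a union bound give
\[
q_n(R)\leq\ee^{-(1-\eta)^4\chi(R)}\sum_{k\geq1}\Big[\ee d\,C_\eta^d\,\ee^{-\eta(1-\eta)^2A_R}\Big]^k .
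\]
The sum is at most $1$ for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $L=\lceil R^4\rceil$. Since $-E'(R)$ is of order $R^{-3}$, we have $E(R)+2\sqrt d/L=E(R')$ with $R'=R-O(1/R)$. Moreover, $4L+1\leq(R')^5$ for large $R$. Lemmas~\ref{l:dim} and \ref{l:key}, Proposition~\ref{p:ub} and Theorem~\ref{t:chi}(a) give
\[
\log N(E(R))\leq\log q_{4L+1}(R')\leq-[1-o(1)]\chi(R).
\]
This matches \eqref{LB}. If $E(R)=E_0+\epsilon$, then $\epsilon=4\sqrt d\sin^2(\pi/2R)$, and so $R=\pi d^{1/4}\epsilon^{-1/2}+O(\sqrt\epsilon)$. Another application of Theorem~\ref{t:chi}(a) completes the proof.
\end{proof}

\appendix

\section{Large deviations of the phase at the spectral edge}\label{a:J}

We prove Proposition~\ref{p:J}. Put $I(z)=-\log\PP(Z\geq z)$. Without disorder $z_\cO^{\infty,n}=n+1$. By continuity, and because $F>0$ on $(0,\infty)$, it follows that $I(z)<\infty$ for all $z$.

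\medskip\noindent
{\bf 1.} \emph{A doubly exponential bound.} Since $Z<\infty$ a.s., we can fix $z_1>1$ such that
\[
p_1=\PP\big(Z\geq(z_1-1)/d\big)\leq1/(2\ee d).
\]
Take $R=\infty$ and $n\in\N$, and suppose that $z_\cO>z\geq z_1$. Let $S$ be the connected component of $\cO$ in $\{x\colon z_x>z_1\}$, which is a skeleton. The first inequality in \eqref{edge} has two consequences for $x\in S$.
\begin{itemize}
\item Each child $y$ satisfies $Z_y\geq z_y\geq(z_1-1)/d$.
\item The harmonic mean is at most the arithmetic mean, so $z_x\leq1+\frac1d\sum_{y\in\ch(x)}z_y$. By convexity, $d^{z_x}\leq\sum_{y\in\ch(x)}d^{z_y}$.
\end{itemize}
Iterating the last inequality gives $|\partial S|\geq d^{z-z_1}$. There are at most $(\ee d)^j$ skeletons with $|\partial S|=j$. Hence
\[
\PP(z_\cO^{\infty,n}>z)\leq\sum_{j\geq d^{z-z_1}}(\ee dp_1)^j\leq2\cdot2^{-d^{z-z_1}}.
\]
Letting $n\to\infty$, we get $\liminf_{z\to\infty}d^{-z}I(z)>0$.

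\medskip\noindent
{\bf 2.} \emph{Comparison of scales.} Let $\underline J(s)$ and $\overline J(s)$ be the lower and the upper limit of $d^{-k}I(s+k)$ as $k\to\infty$ in $\N$. Both are non-decreasing in $s$, both are multiplied by $d$ when $s$ increases by $1$, and both are positive by Step 1. For large $n$, Lemma~\ref{l:grow} with $z=s+n$ gives
\[
I\big(s+n+k-\delta(s+n)\big)\leq d^kI(s+n)+\delta(s+n)\,d^{s+n+k}.
\]
Divide by $d^{n+k}$, let $k\to\infty$, and afterwards take the lower limit in $n$. This shows that $\overline J$ is finite and that
\begin{equation}\label{sand}
\overline J(s-\eta)\leq\underline J(s),\qquad s\in\R,\ \eta>0.
\end{equation}

\medskip\noindent
{\bf 3.} \emph{Convexity.} Let $s_1,\dots,s_d\in\R$ have mean $\bar s$. Suppose that $\zeta_\cO\leq\kappa_n$, and that $Z_{y_i}\geq s_i+n$ at the children $y_1,\dots,y_d$ of $\cO$. The second inequality in \eqref{edge} gives
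\[
\frac1{Z-1}\leq\kappa_n+\frac1d\sum_{i=1}^d\frac1{s_i+n}=\frac1{\bar s+n}+O(n^{-3}),
\]
and so $Z\geq\bar s+n+1-O(1/n)$. By independence, for $\eta>0$ and large $n$,
\[
I(\bar s+n+1-\eta)\leq\sum_{i=1}^dI(s_i+n)+|\log F(\kappa_n)|.
\]
Hence $d\,\overline J(\bar s-\eta)\leq\sum_i\overline J(s_i)$.

Define $J(s)=\lim_{\eta\downarrow0}\overline J(s-\eta)$. Replacing $s_i$ by $s_i-\eta$ and letting $\eta\downarrow0$, we get $dJ(\bar s)\leq\sum_iJ(s_i)$. The choice $s_3=\dots=s_d=\frac12(s_1+s_2)$ shows that $J$ is midpoint convex. Being monotone, it is convex and continuous. Since $J>0$ and $J(s+1)=dJ(s)$, it is strictly increasing.

\medskip\noindent
{\bf 4.} \emph{Convergence.} By \eqref{sand}, $J(s)\leq\underline J(s)\leq\overline J(s)\leq J(s+\eta)$ for all $\eta>0$. Hence $d^{-k}I(s+k)\to J(s)$. The functions are monotone and the limit is continuous, so the convergence is uniform on $[0,1]$. This means that $I(z)/J(z)\to1$. \qed

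\section{Analysis of the variational formula}\label{a:chi}

\begin{proof}[Proof of Theorem~\ref{t:chi}(a)]
The relations $\chi(s+1)=d\chi(s)$ and $\chi(s)\leq\chi(s+\eta)\leq\ee^{(d-1)\eta}\chi(s)$ are inherited from $J$. They give periodicity and Lipschitz continuity. The pair $S=\{\cO\}$, $m\equiv1$ is admissible, so $\chi(s)\leq dJ(s-1)=J(s)$.

For the lower bound put $m_*=2/\log d$. The function $t\mapsto d^{-1/t}$ is convex on $(0,1/m_*]$. So \eqref{mrec} implies that $d^{-m_x}\leq\sum_{y\in\ch(x)}d^{-m_y}$ whenever all children of $x$ have $m_y\geq m_*$. Given an admissible pair, pick $x\in S\cup\partial S$ with $m_x<m_*$ such that $m\geq m_*$ at all its other descendants in $S\cup\partial S$. Iterating from $x$ downwards, we get
\[
\sum_{y\in\partial S}d^{-m_y}\geq d^{-m_x}\geq\ee^{-2}.
\]
Now use $J(z)\geq c_1d^z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:chi}(b)]
Let $K_0$ be the piecewise linear function that interpolates $K_0(j)=d^j$, $j\in\Z$. It is convex and satisfies $K_0(z+1)=dK_0(z)$.

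\medskip\noindent
{\bf 1.} If $V=0$ on $\cT^*_{j-1}$, then $Z\geq j$. Hence $J(0)\leq\log(1/p)/(d(d-1))$.

Conversely, suppose that $Z>1$. Let $S$ be the cluster of $\cO$ in $\{V=0\}\cap\cT^*$, which is a.s.\ finite. Then $Z_y=1$ on $\partial S$. As in Step 1 of Appendix~\ref{a:J}, convexity gives $K_0(Z)\leq d|\partial S|=d((d-1)|S|+1)$. Moreover, $\PP(|S|\geq k)\leq(\ee dp)^k\leq p^{k/2}$. Therefore
\begin{equation}\label{JK}
J(z)\geq\frac{\log(1/p)}{2d(d-1)}K_0(z)\geq\tfrac12J(0)K_0(z).
\end{equation}

\medskip\noindent
{\bf 2.} Put $t_j=1/(j+\frac12)$ for $j\geq0$. Let $W$ on $(0,4]$ be the piecewise linear function that interpolates $W(t_j)=d^{-j}$, with its last piece continued beyond $t_0=2$. Its slope on $[t_{j+1},t_j]$ is $(1-\frac1d)d^{-j}(j+\frac12)(j+\frac32)$, which decreases in $j$. So $W$ is increasing and convex, with $W(\frac45)\geq\frac1{10}$ and $W(4)\leq\frac52$. We claim that
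\begin{equation}\label{W}
W(t)\leq K_0\Big(\frac12-\frac1t\Big)\ \text{ on }(0,4],\qquad W\Big(\frac t{1-t}\Big)\leq dW(t)\ \text{ on }(0,\tfrac45].
\end{equation}
Split the two ranges at the points $t_j$. On each piece, the left-hand side minus the right-hand side is convex, so it suffices to check the end points. At the $t_j$ there is equality. At the two remaining points we need $W(4)\leq K_0(\frac14)=\frac{d+3}4$ and $W(4)\leq dW(\frac45)$. Both hold for $d\geq25$.

\medskip\noindent
{\bf 3.} Given an admissible pair, pick $x\in S\cup\partial S$ with $m_x<\frac14$ such that $m\geq\frac14$ at all its other descendants in $S\cup\partial S$. If $x\in\partial S$, then $K_0(\frac12-m_x)\geq d/4$.

Otherwise, \eqref{mrec} and convexity give
\[
\sum_{y\in\ch(x)}W(1/m_y)\geq dW\Big(\frac1{m_x+1}\Big)\geq dW(\tfrac45)\geq\frac d{10}.
\]
At every other descendant $x'\in S$ of $x$, the second inequality in \eqref{W}, with $t=1/(m_{x'}+1)$, gives $W(1/m_{x'})\leq\sum_{y\in\ch(x')}W(1/m_y)$. Iterate this and use the first inequality in \eqref{W}.

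In both cases, $\sum_{y\in\partial S}K_0(\frac12-m_y)\geq d/10$. By \eqref{JK}, $\chi(\frac12)\geq\frac d{20}J(0)\geq\frac d{20}\chi(0)$, which is the claim.
\end{proof}

\section{Laplace asymptotics}\label{a:lap}

We prove Theorem~\ref{t:lap}. Put $\mathcal L(\tau)=\int\ee^{-\tau(E-E_0)/\sqrt d}N(\dd E)$, and recall that $d^r=\tau/r^3$.

\medskip\noindent
{\bf 1.} We show that $\log\mathcal L(\tau)=-\Theta(\tau)+o(d^r)$, which gives (a). Since $e_R=\pi^2R^{-2}+O(R^{-4})$, we have, uniformly for bounded $s$,
\begin{equation}\label{taylor}
\tau e_{r+s}=\pi^2\tau r^{-2}-2\pi^2s\,d^r+o(d^r).
\end{equation}
By convexity of $R\mapsto R^{-2}$, \eqref{taylor} holds with $\geq$ uniformly in $s\geq0$. By Theorem~\ref{t:main}, uniformly for $s$ bounded from below,
\[
\log N(E(r+s))=-[1+o(1)]\,d^s\Phi(r+s)\,d^r .
\]
The minimisers $s$ in the definition of $\Xi(r)$ lie in a bounded set. Inserting one of them into
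\begin{equation}\label{laplow}
\mathcal L(\tau)\geq\ee^{-\tau e_{r+s}}N(E(r+s))
\end{equation}
gives the lower bound.

For the upper bound fix $C,\eta>0$ and put $s_j=-C+j\eta$. Since $N(E_0)=0$,
\[
\mathcal L(\tau)\leq\ee^{-\tau e_{r-C}}+\sum_{j\geq0}\ee^{-\tau e_{r+s_{j+1}}}N(E(r+s_j)).
\]
Multiply by $\ee^{\pi^2\tau/r^2}$. The first term becomes $\exp[-(2\pi^2C+o(1))d^r]$. Each of the finitely many terms with $s_j\leq C$ is at most $\exp[-(\Xi(r)-2\pi^2\eta+o(1))d^r]$. Each term with $s_j>C$ is at most $\exp[-(c\,d^{s_j}-2\pi^2s_{j+1}-1)d^r]$, with $c=\frac12\min\Phi$. Since $\Xi$ is bounded, the first and the last group are negligible when $C$ is large. Let $\eta\downarrow0$.

\medskip\noindent
{\bf 2.} For (b), take $\tau=n\sqrt d/\Lambda$ and write $d+1+w-E=\Lambda(1-y)$ with $y=(E-E_0)/\Lambda$. The part of the integral with $y\leq1$ is at most $\Lambda^n\mathcal L(\tau)$. It is at least $\Lambda^n\ee^{-o(d^r)}$ times the right-hand side of \eqref{laplow}, because $ny^2=O(\tau/r^4)=o(d^r)$ for $E\leq E(r+s)$.

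If $w>0$, then the remaining part is at most $(2\sqrt d)^n$ in absolute value, which is negligible. If $w=0$, then $N(\dd E)$ is symmetric around $d+1$, because $\cT$ is bipartite. For even $n$ the remaining part then equals the first part.

\medskip\noindent
{\bf 3.} For (c), take $b\equiv1$ and $\PP(V=0)=1-\PP(V=\infty)=1/\ell$. We use the identity (see \cite{LNW})
\[
p_{2n}=(d+1)^{-2n}\int(d+1-E)^{2n}N(\dd E).
\]
Indeed, both sides equal the sum, over the closed paths of length $2n$ from $\cO$, of $(d+1)^{-2n}\ell^{-k}$, where $k$ is the number of vertices that the path visits. Apply (b) with $w=0$. \qed

\end{document}
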